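\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\title{Observability for Schr\"odinger equations on Euclidean balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the regions from which the Schr\"odinger equation can be observed on a Euclidean ball of any dimension. For continuous potentials, and in any positive time, observability holds if and only if the observation sees every great circle of the boundary sphere. Anantharaman, L\'eautaud and Maci\`a had proved this for the disk with a smooth potential. On the disk we allow every bounded potential. In dimension three and higher we show that a bounded potential can destroy observability. The proof carries an inequality from the homogeneous to the inhomogeneous equation.
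\end{abstract}

\maketitle

\section{Introduction}
Let $B$ be the unit ball of $\R^d$, $d\geq2$, let $S=\partial B$, and let $H=-\Delta$ with Dirichlet conditions. Given a real $V\in L^\infty(B)$, put $u=e^{-it(H+V)}u_0$. Let $T>0$, and let $\chi\in C^0(S)$ and $a\in C^0(\overline B)$ be nonnegative. We ask when the following estimates hold:
\begin{align}
\|\nabla u_0\|^2_{L^2(B)}&\leq C\int_0^T\!\!\int_S\chi|\partial_nu|^2\,d\omega dt, &&u_0\in H^1_0(B),\label{obs1}\\
\|u_0\|^2_{L^2(B)}&\leq C\int_0^T\!\!\int_Ba|u|^2\,dxdt, &&u_0\in L^2(B).\label{obs2}
\end{align}
By duality they express exact controllability from the boundary and from the interior. Lebeau's geometric control condition~\cite{Le}, that every billiard trajectory be observed, is very demanding here. Diameters are trajectories, so $\{\chi>0\}$ would have to cover half of $S$. In the opposite direction, whispering gallery modes show that $a$ cannot vanish near $S$ (see~\cite{CFNS}). On the disk, Anantharaman, L\'eautaud and Maci\`a~\cite{ALM} closed the gap.

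\begin{thm}[\cite{ALM}]\label{th.1}
Let $d=2$, $V\in C^\infty(\overline B)$ and $T>0$. Then \eqref{obs1} holds if $\chi\not\equiv0$, and \eqref{obs2} holds if $a|_S\not\equiv0$.
\end{thm}

\begin{rem}
This leaves two questions open. The first is the case $d\geq3$, where to our knowledge no geometric characterization was available, even for $V=0$. The second is that of rough potentials. These have been studied on tori~\cite{BBZ,Bo,BZ} (see~\cite{Ja,AM} for the free and continuous cases) and on hyperbolic surfaces~\cite{WZZ}.
\end{rem}

In this note we answer both questions. Say that a nonnegative continuous function on $S$ satisfies \emph{condition} (G) if there is no great circle on which it vanishes identically.

\begin{thm}\label{th.2}
Let $d\geq2$, $T>0$ and $V\in C^0(\overline B)$. Then \eqref{obs1} holds if and only if $\chi$ satisfies {\rm(G)}, and \eqref{obs2} holds if and only if $a|_S$ satisfies {\rm(G)}. When $d=2$, condition {\rm(G)} is sufficient for every real $V\in L^\infty(B)$.
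\end{thm}

For example, an arbitrarily thin band around an equator controls the whole ball. By~\cite[Theorem 2.3]{AL}, it also follows that waves in $B$ with a damping $a$ such that $a|_S$ satisfies (G) are stable at rate $t^{-1/2}$. The restriction on the dimension in the last statement of Theorem~\ref{th.2} cannot be removed.

\begin{thm}\label{th.3}
Let $d\geq3$. There exist a real $V\in L^\infty(B)$ and $\eps>0$ such that \eqref{obs1} and \eqref{obs2} fail for every $T$, whenever $\chi$ and $a$ are supported in $\{|x_2|<\eps,\ |x|>1-\eps\}$. This set contains the equator $S\cap\{x_2=0\}$, which meets every great circle.
\end{thm}

One step of our proof parallels Burq's note~\cite{Bu}. There the potential is treated as a source, and the Duhamel term is approximated by time-truncated free waves, using the Christ--Kiselev partition~\cite{CK}. Burq transfers in this way the absolute continuity of semi-classical measures on tori. We transfer a lower bound on boundary traces, which confines every unobserved solution to finitely many families of periodic trajectories. On each family the potential can then be averaged. The grouping of frequencies into clusters is modelled on the toral arguments of~\cite{Ja,Bo,BZ}, and for $d=2$ the averaged equations are those of~\cite{ALM}. Theorem~\ref{th.1} itself is not used.

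\section{Homogeneous Schr\"odinger equations}

Let $\cH_\ell$ be the space of spherical harmonics of degree $\ell$, and write $\nu=\ell+\frac{d-2}2$. A \emph{mode} is a pair $m=(\ell,\lambda)$, where $\lambda$ is a positive zero of the Bessel function $J_\nu$. Put
$$E_m=\lambda^2,\qquad R_m(r)=\sqrt{2r}\,J_\nu(\lambda r)/J_\nu'(\lambda),$$
so that $\|R_m\|_{L^2(0,1)}=1$ and $R_m'(1)=\sqrt2\lambda$. Every $u\in L^2(B)$ has an orthogonal expansion
$$u(r\omega)=r^{-\frac{d-1}2}\sum_mR_m(r)u_m(\omega),\qquad u_m\in\cH_\ell,$$
and $H$ multiplies $u_m$ by $E_m$. We denote by $\Pi_c$ the projector on a set $c$ of modes, and use the normalized trace
$$\cB u=2^{-1/2}\partial_nH^{-1/2}u=\sum_mu_m .$$
It is an isometry on the range of $\Pi_c$ if the modes of $c$ have distinct degrees. Recall that $\lambda>\nu$, and that the zeros of one $J_\nu$ are more than $3$ apart. The upper bound in Ingham's inequality, applied in each degree, gives
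\begin{equation}\label{adm}
\int_0^T\|\cB e^{-itH}u_0\|^2_{L^2(S)}dt\leq C_T\|u_0\|^2 .
\end{equation}

We record two elementary bounds. If $u,v$ are free waves of norm at most $1$, $I\subset[0,T]$ is an interval and $A_{mm'}:\cH_{\ell'}\to\cH_\ell$ are operators, Schur's test gives
\begin{equation}\label{schur}
\Bigl|\int_I\sum_{m,m'}\langle A_{mm'}u_{m'},v_m\rangle dt\Bigr|\leq\sup_m\sum_{m'}\bigl(\|A_{mm'}\|+\|A_{m'm}\|\bigr)\min\Bigl(T,\frac2{|E_m-E_{m'}|}\Bigr).
\end{equation}
If a family of numbers $\lambda'>0$ has boundedly many members in each unit interval, then for fixed $c>0$
\begin{equation}\label{far}
\sum_{|\lambda'-\lambda|\geq c}|\lambda^2-\lambda'^2|^{-1}=O(\lambda^{-1}\log\lambda).
\end{equation}

\subsection{Near coincidences of eigenvalues}
A \emph{line} is a pair $L=(p/q,N)$, with $p/q\in(0,\frac12]$ irreducible and $N$ a large integer. It corresponds to the periodic billiard trajectories with $q$ reflections and winding number $p$. Set
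$$\beta=\frac{\pi p}q,\qquad\lambda_L=\frac1{\sin\beta}\Bigl(\frac{\pi N}q+\frac{(d-2)\beta}2-\frac\pi4\Bigr),\qquad\nu_L=\lambda_L\cos\beta,$$
$$L^K=\{m:\ p\ell\equiv N\bmod q,\ \ |\nu-\nu_L|\leq K,\ \ |\lambda-\lambda_L|\leq1\}.$$
For $\cos\beta<r\leq1$ define
$$\varrho(r)=\frac r{\sin\beta\sqrt{r^2-\cos^2\beta}},\qquad\vartheta(r)=\beta-\arccos\frac{\cos\beta}r ,$$
and extend $\varrho$ by zero. Note that $\int_0^1\varrho\,dr=1$.

\begin{lem}\label{lem.lines}
{\rm(i)} Fix $p/q$ and $K$, and let $N\to\infty$. Then $L^K$ contains exactly one mode of each degree allowed by its first two conditions. These modes satisfy $\lambda=\lambda_L+o(1)$ and
\begin{align}
E_m&=E_L-\frac{(\nu-\nu_L)^2}{\sin^2\beta}+o(1),\label{energy}\\
R_m&=\sqrt{2\varrho}\,\sin\bigl(\lambda_L\psi+(\nu-\nu_L)\vartheta\bigr)+o(1)\quad\text{in }L^2(0,1).\label{radial}
\end{align}
Here $E_L=\lambda_L^2+O(1)$ depends only on $L$, and $\psi$ depends only on $\beta$ and has $\psi'>0$ on $(\cos\beta,1]$.

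{\rm(ii)} Given $G$ and $R$, there exist $K$ and $\Lambda$ with the following property. Two distinct modes with $\lambda\geq\Lambda$, $|\ell-\ell'|\leq G$ and $|E_m-E_{m'}|\leq R$ belong to a common $L^K$ with $q\leq G$.
\end{lem}

\begin{proof}
Let $\Phi(\nu,x)=\sqrt{x^2-\nu^2}-\nu\arccos(\nu/x)$. We use Debye's expansion (\cite[\S8.41]{Wa}, see also~\cite{Sh}): as $x\to\infty$, uniformly for $0\leq\nu\leq(1-\eps)x$,
\begin{equation}\label{debye}
J_\nu(x)=\sqrt{\tfrac2\pi}\,(x^2-\nu^2)^{-1/4}\Bigl(\sin\Bigl(\Phi+\frac\pi4+\frac{g(\nu/x)}x\Bigr)+O(x^{-2})\Bigr).
\end{equation}
The function $g$ is smooth on $[0,1)$, and the leading term of $J_\nu'$ is obtained by differentiating the phase. This is the saddle point expansion of Sommerfeld's integral, whose saddle is uniformly nondegenerate in this range. Since $\partial_\nu\Phi=-\arccos(\nu/x)$, Taylor's formula gives, for $\nu-x\cos\beta=O(1)$,
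\begin{equation}\label{taylor}
\Phi+\frac\pi4=(x-\lambda_L)\sin\beta+\frac\pi q(N-p\ell)+\frac{(\nu-x\cos\beta)^2}{2x\sin\beta}+O(x^{-2}).
\end{equation}

(i) If $p\ell\equiv N$, then $J_\nu$ changes sign near $\lambda_L$, at a point $\lambda$ with
$$(\lambda-\lambda_L)\sin\beta=-\frac{(\nu-\nu_L)^2}{2\lambda_L\sin\beta}-\frac{g(\cos\beta)}{\lambda_L}+O(\lambda_L^{-2}).$$
By the spacing of the zeros there is no other zero within distance $1$ of $\lambda_L$. This proves \eqref{energy}. Next, \eqref{debye} gives
$$R_m(r)=\sqrt{2\varrho}\,\sin\bigl(\Phi(\nu,\lambda r)-\Phi(\nu,\lambda)\bigr)+o(1),$$
locally uniformly on $(\cos\beta,1]$. Expanding the phase in $\nu-\nu_L$ gives the phase in \eqref{radial}, with $\psi(r)=\Phi(\cos\beta,r)-\Phi(\cos\beta,1)$. Since $\int\varrho=1=\|R_m\|^2$, the mass of $R_m$ on $(0,\cos\beta+\delta)$ is small for small $\delta$ and large $N$. Hence the convergence holds in $L^2(0,1)$.

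(ii) We have $\lambda'-\lambda=O(1/\lambda)$, so $\ell'\neq\ell$. Say $\nu'=\nu+s$ with $1\leq s\leq G$. We first show that $\nu\leq(1-\eps)\lambda$ for some $\eps=\eps(G)>0$.

Suppose not, and let $\lambda=j_{\nu,n}$ be the $n$-th zero. The numbers $j_{\nu,k}^2$ are the Dirichlet eigenvalues of $-\partial_r^2+(\nu^2-\frac14)r^{-2}$ on $(0,1)$. By the min-max principle,
$$j_{\nu,k}^2+\nu'^2-\nu^2\leq j_{\nu',k}^2\leq\frac{\nu'^2-1/4}{\nu^2-1/4}\,j_{\nu,k}^2 .$$
Thus $\frac12\leq j_{\nu',k}-j_{\nu,k}\leq2G$ for $k\leq n$, if $\eps$ is small and $\lambda$ is large. If $n\geq2$, Sturm comparison for $\sqrt xJ_\nu(x)$ gives $\lambda-j_{\nu,n-1}\geq\pi/\sqrt{3\eps}\geq2G+1$. So every zero of $J_{\nu'}$ is at distance at least $\frac12$ from $\lambda$, a contradiction.

We can therefore apply \eqref{debye} to both zeros and subtract the phases. This gives $s\arccos(\nu/\lambda)\in\pi\Z+O(1/\lambda)$. Hence $\nu-\lambda\cos\beta=O(1)$ for some $\beta=\pi p/q\in(0,\frac\pi2]$ with $q\mid s$. By \eqref{taylor}, $\lambda=\lambda_L+O(1/\lambda)$ for some $N\equiv p\ell\equiv p\ell'$. Both modes then lie in $L^K$, with $K=K(G,R)$.
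\end{proof}

By (i), for given $G$ and $K$ the sets $L^K$ with $q\leq G$ are pairwise disjoint once finitely many lines are discarded. We always discard these lines.

\subsection{Lifting to great circles}
Let $\Sigma=\{z\in\C^d:z\cdot z=0,\ |z|^2=2\}$, with its $O(d)$-invariant probability measure. The orbits of $z\mapsto e^{i\theta}z$ are mapped by $z\mapsto\Re z$ onto the great circles of $S$. Let $D=-i\partial_\theta$ be the generator of this action. For $h\in C^0(S)$ put $\tilde h(z)=h(\Re z)$. The next lemma is a form of Weinstein's averaging on the sphere~\cite{We}. The map $\cJ$ goes back to~\cite{BT}.

\begin{lem}\label{lem.lift}
There is an isometry $\cJ:L^2(S)\to L^2(\Sigma)$ such that $D\cJ=\ell\cJ$ on $\cH_\ell$, and such that for every $h\in C^0(S)$ the norm of $\cJ h-\tilde h\cJ$ on $\cH_\ell$ tends to $0$ as $\ell\to\infty$.
\end{lem}

\begin{proof}
View $Y\in\cH_\ell$ as a harmonic homogeneous polynomial. Restriction to $\Sigma$ is nonzero and $O(d)$-equivariant. By Schur's lemma, $\cJ Y=\gamma_\ell Y|_\Sigma$ is an isometry for a suitable $\gamma_\ell>0$. The ranges for different $\ell$ lie in different eigenspaces of $D$, so they are orthogonal.

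Let $\|Y\|=1$. On $S$ we have $x_iY=Y_i^++Y_i^-$, where
$$Y_i^-=\frac{\partial_iY}{2\ell+d-2}\in\cH_{\ell-1},\qquad Y_i^+=x_iY-|x|^2Y_i^-\in\cH_{\ell+1}.$$
Here $\sum_i\|Y_i^-\|^2=\ell/(2\ell+d-2)$, so both sums $\sum_i\|Y_i^\pm\|^2$ tend to $\frac12$. Since $z\cdot z=0$, we have $\cJ Y_i^+=\tau_\ell z_i\cJ Y$ with $\tau_\ell=\gamma_{\ell+1}/\gamma_\ell$. Summing the squared norms gives $\tau_\ell\to\frac12$.

Taking adjoints, $\cJ Y_i^-$ is the orthogonal projection of $\tau_{\ell-1}\bar z_i\cJ Y$ on $\cJ\cH_{\ell-1}$. Therefore
$$\sum_i\|\tau_{\ell-1}\bar z_i\cJ Y-\cJ Y_i^-\|^2=2\tau_{\ell-1}^2-\frac\ell{2\ell+d-2}\longrightarrow0 .$$
This proves the claim for $h=x_i$. It follows for polynomials by induction, and for continuous functions by density.
\end{proof}

\subsection{A lower bound for the trace}
Assume that $\chi$ satisfies (G). Choose a polynomial $\chi_0\leq\chi$ whose means over great circles are all positive, and let $G_0=\max(2,\deg\chi_0)$. For $Y\in\cH_\ell$, the function $|\cJ Y|$ is constant on orbits. By Lemma~\ref{lem.lift} there is $c_0>0$ such that
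\begin{equation}\label{single}
\int_S\chi_0|Y|^2\geq c_0\|Y\|^2\ \text{ for large }\ell,\qquad\int_S\chi|Y|^2\geq c_0\|Y\|^2\ \text{ for all }\ell .
\end{equation}
For the finitely many small degrees we used that spherical harmonics are analytic.

Call a line \emph{resonant} if $q\leq G_0$. With sums running over resonant lines, define $\Pi^K=\sum_L\Pi_{L^K}$ and
$$Q_K(u)=\int_S\chi|\cB u|^2-c_0\|(1-\Pi^K)u\|^2-\sum_L\int_S\chi|\cB\Pi_{L^K}u|^2 .$$

\begin{prop}\label{prop.free}
Let $\delta>0$. For every sufficiently large $K$ there is $\Lambda$ such that
$$\int_IQ_K(e^{-itH}u_0)\,dt\geq-\delta\|u_0\|^2$$
for all intervals $I\subset[0,T]$ and all $u_0$ made of modes with $\lambda\geq\Lambda$.
\end{prop}

\begin{proof}
Let $\|u_0\|=1$ and $0<\eta<1$. Take a polynomial $\chi_1$ with $|\chi-\chi_1|\leq\eta$, and put $G=\max(G_0,\deg\chi_1)$. Divide the modes into \emph{clusters}: the sets $L^K$ with $q\leq G$, and singletons. Expand
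$$\int_S\chi_1|\cB u|^2=\sum_{m,m'}\langle\chi_1u_{m'},u_m\rangle .$$
Only pairs with $|\ell-\ell'|\leq G$ contribute. Given $R$, Lemma~\ref{lem.lines}(ii) shows that such pairs from different clusters have $|E_m-E_{m'}|>R$, once $K$ and $\Lambda$ are large. By \eqref{schur} and \eqref{far}, the integral over $I$ of all these terms is $O_G(R^{-1}+\Lambda^{-1}\log\Lambda)$, which we make smaller than $\eta$. Using \eqref{adm} to return from $\chi_1$ to $\chi$, we get
$$\int_I\!\int_S\chi|\cB u|^2\geq\sum_{\text{clusters }c}\int_I\!\int_S\chi|\cB\Pi_cu|^2-C\eta ,$$
with $C$ independent of $\eta$.

For a singleton, $\int_S\chi|\cB\Pi_cu|^2\geq c_0\|\Pi_cu\|^2$ by \eqref{single}. The same bound holds for $c=L^K$ with $q>G_0$. Indeed the degrees in $c$ are then large and differ by more than $\deg\chi_0$, so replacing $\chi$ by $\chi_0$ removes the cross terms. The remaining clusters are the resonant ones.
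\end{proof}

\section{Inhomogeneous Schr\"odinger equations}

\begin{defn}
A \emph{forced wave} is a solution on $[0,T]$ of $(i\partial_t-H)u=f$, with $u(0)\in L^2(B)$ and $f\in L^1((0,T);L^2(B))$. Its \emph{size} is $\|u(0)\|+\|f\|_{L^1L^2}$. A sequence $(u_j)$ of forced waves of bounded size is of \emph{high frequency} if $\sup_t\|\Pi_mu_j(t)\|\to0$ for every mode $m$.
\end{defn}

\begin{thm}\label{th.4}
Let $\chi$ satisfy {\rm(G)} and let $\eta>0$. For every sufficiently large $K$, every high frequency sequence of forced waves of size at most $1$ satisfies
$$\liminf_{j\to\infty}\int_0^TQ_K(u_j)\,dt\geq-\eta .$$
\end{thm}

So an unobserved sequence lives on the resonant lines, and its components on these lines are unobserved separately. Nothing is required of the source beyond a bound in $L^1L^2$.

The proof uses the following version of the argument of~\cite{Bu}, in which $H$ may be any self-adjoint operator on a Hilbert space $X$. An operator $\cC$, bounded from $D(H)$ to a Hilbert space, is \emph{admissible} with constant $C_0$ if $\|\cC e^{-itH}g\|_{L^2(0,T)}\leq C_0\|g\|$. By Minkowski's inequality, $\cC u$ is then defined for forced waves, and its norm in $L^2(0,T)$ is at most $C_0$ times the size of $u$.

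\begin{lem}\label{lem.ck}
Let $Q(u)=\Re\langle\cC_1u,\cC_2u\rangle$, where $\cC_1,\cC_2$ are admissible with constant $C_0$. Assume that $\int_IQ(e^{-itH}g)dt\geq-\delta\|g\|^2$ for all $g\in X$ and all intervals $I\subset[0,T]$. Then for every forced wave of size at most $1$, every such $I$ and every integer $n\geq1$,
$$\int_IQ(u)\,dt\geq-n\delta-3C_0^2n^{-1/2}.$$
\end{lem}

\begin{proof}
Cut $[0,T]$ into $n$ intervals $I_k=[t_k,t_{k+1})$ such that $\|f\|_{L^1(I_k;X)}\leq1/n$, and let
$$u^\sharp(t)=\sum_k1_{I_k}(t)\,e^{-i(t-t_k)H}u(t_k).$$
On $I_k$, the difference $u-u^\sharp$ is a forced wave of size at most $1/n$. Summing the squares over $k$ gives $\|\cC_i(u-u^\sharp)\|_{L^2(0,T)}\leq C_0n^{-1/2}$. Hence the integrals of $Q(u)$ and $Q(u^\sharp)$ over $I$ differ by at most $3C_0^2n^{-1/2}$. Since $\|u(t_k)\|\leq1$, the hypothesis on each $I\cap I_k$ gives $\int_IQ(u^\sharp)\geq-n\delta$.
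\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.4}]
By \eqref{adm} and the identity $\sum_L\|\cB\Pi_{L^K}u\|^2=\|\Pi^Ku\|^2$, the form $Q_K$ is as in Lemma~\ref{lem.ck}, with $C_0$ independent of $K$. Choose $n$, and then $\delta$, so that $n\delta+3C_0^2n^{-1/2}\leq\eta$. Take $K$ and $\Lambda$ from Proposition~\ref{prop.free}, and apply the lemma on the space spanned by the modes with $\lambda\geq\Lambda$. The other modes are finitely many, and their contribution tends to $0$.
\end{proof}

\section{Potentials}

Adding a constant to $V$, we assume $V\geq0$. Solutions of $(i\partial_t-H-V)u=0$ are forced waves with $f=Vu$. If the data $u_j(0)$ tend weakly to $0$, then $\sup_{t\leq T}\|\mathcal Ku_j(t)\|\to0$ for every compact operator $\mathcal K$. In particular the sequence is of high frequency. Such sequences are all we need to consider, by the uniqueness-compactness argument of~\cite{BLR}.

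\begin{lem}\label{lem.blr}
Let $A$ be self-adjoint, and let $\cC$ be admissible for $A$ and annihilate no eigenvector of $A$. Assume that, for each $T>0$, every sequence $g_j\rightharpoonup0$ with $\|\cC e^{-itA}g_j\|_{L^2(0,T)}\to0$ converges strongly. Then $\|g\|\leq C_T\|\cC e^{-itA}g\|_{L^2(0,T)}$ for every $T>0$.
\end{lem}

\begin{proof}
The space $\mathcal N_T$ of data unobserved on $(0,T)$ is finite dimensional, and it decreases with $T$. So $\mathcal N_{T_1}=\mathcal N_{T_2}$ for some $0<T_1<T_2\leq T$. This space is invariant under $e^{-itA}$ for small $t>0$. It contains no eigenvector, so it is trivial, and so is $\mathcal N_T$. A normalized sequence contradicting the estimate would thus tend weakly to $0$, which the assumption excludes.
\end{proof}

The main step towards Theorem~\ref{th.2} is the following.

\begin{prop}\label{prop.main}
Let $\chi$ satisfy {\rm(G)}. Assume that $V$ is continuous, or that $d=2$ and $V$ is bounded. If $u_j=e^{-it(H+V)}u_j(0)$ satisfies $u_j(0)\rightharpoonup0$ and $\int_0^T\!\int_S\chi|\cB u_j|^2\to0$, then $u_j(0)\to0$ strongly.
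\end{prop}

The hypothesis on $V$ enters through an approximation property. For fixed $K$ and $\eps>0$ there is a polynomial $V_1$ such that
\begin{equation}\label{approx}
\|(V-V_1)\Pi_m\|\leq\eps\quad\text{for all but finitely many modes of the resonant sets }L^K .
\end{equation}
This is clear if $V$ is continuous. If $d=2$, normalized spherical harmonics are uniformly bounded, and \eqref{radial} gives
$$\limsup\|(V-V_1)\Pi_m\|^2\leq C\iint|V-V_1|^2\varrho\,drd\omega .$$
Only finitely many densities $\varrho$ occur, so the right side can be made small for all of them.

We first treat a single line.

\begin{lem}\label{lem.one}
Under the assumptions of Proposition~\ref{prop.main}, there is $C_1=C_1(T,\chi,V)$ with the following property. Let $K_0$ be given, let $K$ be large enough, and then let $N$ be large enough. For a resonant line $L$, put $H_L=\Pi_{L^K}(H+V)\Pi_{L^K}$. Then every $v=e^{-itH_L}v_0$, with $v_0$ in the range of $\Pi_{L^K}$, satisfies
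$$\|v_0\|^2\leq C_1\int_0^{T/2}\Bigl(\int_S\chi|\cB v|^2+\|(1-\Pi_{L^{K_0}})v\|^2\Bigr)dt .$$
\end{lem}

\begin{proof}
We may fix $p/q$. If $p/q<\frac12$, we work on $L^2(\Sigma)$ and average $V$ over the periodic trajectories:
$$W(z)=\frac1{2q}\sum_{k=1}^q\sum_\pm\int_0^1V\bigl(r\Re(e^{i(2\pi k/q\pm\vartheta(r))}z)\bigr)\varrho(r)\,dr .$$
If $p/q=\frac12$, then $\nu_L=0$, $\varrho=1$ and $\vartheta=0$. In that case we work on $L^2(S)$, we let $W(\omega)=\frac12\int_{-1}^1V(r\omega)dr$, we replace $\cJ$ by the identity and $\tilde h$ by $h$, and we let $D$ be multiplication by $\ell$ on $\cH_\ell$. In both cases set
$$D_L=D+\tfrac{d-2}2-\nu_L,\qquad A_L=E_L-\frac{D_L^2}{\sin^2\beta}+W,\qquad\one^K=1_{|D_L|\leq K}.$$

\emph{Step 1.} We claim that, in operator norm on the range of $\Pi_{L^K}$,
\begin{equation}\label{inter}
\cJ\cB H_L=\one^KA_L\cJ\cB+o(1),\qquad N\to\infty .
\end{equation}
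The contribution of $H$ is given by \eqref{energy}. Let $V$ be continuous, and let $m,m'\in L^K$ and $s=\ell'-\ell\in q\Z$. The block $\Pi_{m'}V\Pi_m$ multiplies $v_m$ by $\int V(r\omega)R_mR_{m'}dr$ and projects on $\cH_{\ell'}$. By \eqref{radial} and the Riemann--Lebesgue lemma, this multiplier converges uniformly to
$$V_s(\omega)=\int_0^1V(r\omega)\cos(s\vartheta(r))\varrho(r)\,dr .$$
If $p/q<\frac12$, the degrees tend to infinity, and Lemma~\ref{lem.lift} replaces $\cJ V_s$ by $\tilde V_s\cJ$. Along each orbit, $\tilde V_s$ and $W$ have the same $s$-th Fourier coefficient, and $W$ has only frequencies in $q\Z$. This proves \eqref{inter}. If $p/q=\frac12$, it suffices to note that $W$ is the even part of $V_s$.

If $d=2$ and $V$ is only bounded, apply this to the polynomials in \eqref{approx}. Their averages approximate $W$ in $L^2$. This is enough, since the range of $\one^K$ has bounded dimension and is spanned by exponentials.

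\emph{Step 2.} We claim that, uniformly in $N$,
\begin{equation}\label{model}
\|g\|^2\leq C\int_0^{T/2}\!\!\int\tilde\chi\,|e^{-itA_L}g|^2\,dt .
\end{equation}
If $p/q<\frac12$, the operator $A_L$ acts on each orbit separately. We use~\cite[Proposition 3.1]{BBZ}: for a bounded real potential $W$ on the circle, the group generated by $i((\partial_\theta+ik)^2-W)$ is observable from any nonempty open set in any positive time, with a constant independent of $k\in[0,1)$. After a change of gauge and a linear change of time, this gives \eqref{model} on each orbit, because $\chi$ satisfies (G). For $d=2$ there are only two orbits. For $d\geq3$, the restrictions of $W$ and $\tilde\chi$ depend continuously on the orbit in the uniform norm. By Duhamel's formula the constant is locally uniform, hence uniform. We then integrate over the orbits.

If $p/q=\frac12$, then $A_L=\Delta_S+W$ up to a constant, and \eqref{model} is observability on the sphere under geometric control. It also follows from the arguments above. Distinct eigenvalues of $\Delta_S$ are at distance at least the larger degree. So the proofs of Proposition~\ref{prop.free} and Theorem~\ref{th.4} apply with singletons as the only clusters. We conclude by Lemma~\ref{lem.blr} and unique continuation for eigenfunctions.

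\emph{Step 3.} Let $y=\cJ\cB v$, so that $\|y\|=\|v_0\|$. By \eqref{inter},
$$(i\partial_t-A_L)y=-(1-\one^K)Wy+o(1)\|v_0\| .$$
The norm $\eps_K$ of $(1-\one^K)W\one^{K_0}$ tends to $0$ as $K\to\infty$, uniformly in $N$. To see this, approximate $W$ by polynomials, uniformly if $V$ is continuous and in $L^2$ if $d=2$. Thus the right side has norm at most
$$\|V\|_\infty\|(1-\Pi_{L^{K_0}})v\|+(\eps_K+o(1))\|v_0\| .$$
By Lemma~\ref{lem.lift}, $\int\tilde\chi|y|^2=\int_S\chi|\cB v|^2+o(1)\|v_0\|^2$. We combine \eqref{model} with Duhamel's formula and absorb the small terms.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.main}]
Suppose that $\|u_j(0)\|=1$, and let $0<\eta<1$. Below, $C$ is independent of $\eta$, $K_0$, $K$ and $j$. Choose $K_0$ large enough for Theorem~\ref{th.4}, and then $K\geq K_0$ large enough for Lemma~\ref{lem.one}. For large $j$,
\begin{equation}\label{small}
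\int_0^T\Bigl(\|(1-\Pi^{K_0})u_j\|^2+\|(1-\Pi^K)u_j\|^2+\sum_L\int_S\chi|\cB\Pi_{L^K}u_j|^2\Bigr)dt\leq C\eta .
\end{equation}
Pick $t_j\in[0,T/2]$ with $\|(1-\Pi^K)u_j(t_j)\|^2\leq C\eta$. Let $V^K=\sum_L\Pi_{L^K}V\Pi_{L^K}$, and let $v_j$ solve
$$(i\partial_t-H-V^K)v_j=0,\qquad v_j(t_j)=\Pi^Ku_j(t_j).$$
Each $\Pi_{L^K}v_j$ evolves under $H_L$ and has constant norm, so $(v_j)$ is of high frequency. With $Z=\Pi^KV\Pi^K-V^K$,
\begin{equation}\label{pair}
\frac d{dt}\Re\langle u_j,v_j\rangle=\Im\langle V(1-\Pi^K)u_j,v_j\rangle+\Im\langle Zu_j,v_j\rangle .
\end{equation}

The operator $Z$ couples only modes of different resonant sets $L^K$. These modes have boundedly many $\lambda'$ in each unit interval. We estimate the sum \eqref{schur} for $Z$ as $\lambda\to\infty$. The terms with $|\lambda-\lambda'|\geq1/G_0$ tend to $0$ by \eqref{far}. There are boundedly many other terms. They come from a different fraction $p/q$, because the numbers $\lambda_L$ for one fraction are at least $\pi/G_0$ apart. For these terms $|\ell-\ell'|\to\infty$, so $\|\Pi_mV\Pi_{m'}\|\to0$ by \eqref{approx}.

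Hence the hypothesis of Lemma~\ref{lem.ck} holds for the form $\Im\langle Zu,v\rangle$ on pairs $(u,v)$ made of modes with $\lambda\geq\Lambda$, with $\delta\to0$ as $\Lambda\to\infty$. It follows that the integral of the last term of \eqref{pair}, over any interval, is bounded below by $-o(1)$. The integral of the first term is $O(\sqrt\eta)$ by \eqref{small}. Both waves have constant norm, so for large $j$
$$\|u_j(t)-v_j(t)\|^2\leq C\sqrt\eta,\qquad t_j\leq t\leq T .$$

Consequently \eqref{small} holds for $v_j$ on $[t_j,t_j+T/2]$, with $\sqrt\eta$ in place of $\eta$. Apply Lemma~\ref{lem.one} to each $\Pi_{L^K}v_j$ and sum over $L$. The finitely many lines with small $N$ contribute $o(1)$. We obtain
$$1-C\eta\leq\|v_j(t_j)\|^2\leq C\sqrt\eta+o(1),$$
which is false for small $\eta$.
\end{proof}

It remains to relate $\cB$ to the observations in \eqref{obs1} and \eqref{obs2}. The next lemma holds for every bounded $V\geq0$. Part (b) is the multiplier argument of~\cite{Ma}.

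\begin{lem}\label{lem.loc}
Let $w_j=e^{-it(H+V)}w_j(0)$ with $w_j(0)\rightharpoonup0$. Let $u_j=(H+V)^{-1/2}w_j$ and $\varphi\in C^\infty(\overline B)$. All limits below are in $L^2$ of time and space.

{\rm(a)} $\partial_nu_j-\sqrt2\,\cB w_j\to0$.

{\rm(b)} $\varphi w_j\to0$ if and only if $\nabla(\varphi H^{-1/2}w_j)\to0$. In that case $\varphi\,\partial_nu_j\to0$.
\end{lem}

\begin{proof}
We use the formula $A^{-1/2}=\frac1\pi\int_0^\infty(A+s)^{-1}s^{-1/2}ds$. The resolvent identity shows that $(H+V)^{-1/2}-H^{-1/2}$ maps $L^2$ to $D(H)\subset H^2(B)$. Its normal trace is therefore compact, which proves (a). Next,
$$[\varphi,(H+s)^{-1}]=(H+s)^{-1}[H,\varphi](H+s)^{-1}$$
has norm $O((1+s)^{-3/4})$ from $L^2$ to $D(H^{3/4})$. Hence
\begin{equation}\label{comm}
[\varphi,H^{-1/2}]:L^2(B)\to H^1_0(B)\ \text{ is compact}.
\end{equation}
This gives the equivalence in (b).

The function $y=\varphi u_j$ solves $(i\partial_t-H)y=h$ with $h$ bounded in $L^\infty L^2$. The Rellich identity, with multiplier $x\cdot\nabla\bar y+\frac d2\bar y$, gives
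$$\int_0^T\!\!\int_S|\partial_ny|^2\leq C\bigl(\|y\|^2_{L^2H^1}+\|y\|_{L^\infty L^2}\|y\|_{L^\infty H^1}+\|h\|_{L^2L^2}\|y\|_{L^2H^1}\bigr).$$
Here $y$ is bounded in $L^\infty H^1$ and tends to $0$ in $L^\infty L^2$. If $\varphi w_j\to0$, it also tends to $0$ in $L^2H^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.2}]
\emph{Sufficiency.} The operator $(H+V)^{-1/2}$ is an isomorphism from $L^2$ onto $H^1_0$. To prove \eqref{obs1}, apply Lemma~\ref{lem.blr} with $\cC=\chi^{1/2}\partial_n(H+V)^{-1/2}$. This operator is admissible, since it differs from $\sqrt{2\chi}\,\cB$ by a compact operator. It annihilates no eigenfunction, by unique continuation from Cauchy data. The assumption on sequences follows from Lemma~\ref{lem.loc}(a) and Proposition~\ref{prop.main}.

To prove \eqref{obs2}, take $\cC=a^{1/2}$. By compactness there is a real $\varphi\in C^\infty(\overline B)$ with $\varphi^2\leq Ca$ such that $\varphi^2|_S$ satisfies (G). If $w_j(0)\rightharpoonup0$ and $a^{1/2}w_j\to0$, then $\varphi\,\cB w_j\to0$ by Lemma~\ref{lem.loc}. We conclude in the same way.

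\emph{Necessity.} Let $V$ be continuous. After a rotation, suppose that $\chi$, or $a$, vanishes on $\gamma=S\cap\{x_1^2+x_2^2=1\}$. Put
$$M=-i(x_1\partial_2-x_2\partial_1),\qquad P=1-MH^{-1/2}.$$
The operator $P$ is bounded and commutes with $H$. By \eqref{comm} and density, $[P,V]$ is compact.

Let $w_j(0)$ be the normalized eigenfunction of $H$ with angular part $(\omega_1+i\omega_2)^j$ and with $\lambda$ the first zero of $J_\nu$. Since $\lambda/j\to1$, we have $Pw_j(0)\to0$. The equation $(i\partial_t-H-V)Pw_j=[P,V]w_j$ then gives $Pw_j\to0$ uniformly on $[0,T]$. Thus $y_j=H^{-1/2}w_j$ satisfies $\|My_j\|\to1=\|\nabla y_j\|$. As $|My_j|^2\leq(x_1^2+x_2^2)|\nabla y_j|^2$, we get
$$\int_B(1-x_1^2-x_2^2)|\nabla y_j|^2dx\longrightarrow0 .$$
By Lemma~\ref{lem.loc}, $\varphi w_j\to0$ and $\varphi\,\partial_nu_j\to0$ for every $\varphi$ vanishing near $\gamma$. For each $\eps>0$, the weight is bounded by $\eps+C_\eps\varphi^2$ for some such $\varphi$. So the corresponding estimate fails.
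\end{proof}

\section{A counterexample}

We now prove Theorem~\ref{th.3}. When $d\geq3$, waves can concentrate on a plane, and a bounded potential can oscillate at a different frequency near each plane of a sequence. Such an oscillation couples clockwise and anticlockwise triangular trajectories where they cross. The averaged potential is then no longer a multiplication operator.

\emph{The quasimodes.} Take $p/q=\frac13$, so that $\cos\beta=\frac12$. For each $N$ choose a degree $\ell_0\equiv N\bmod3$ with $|\nu_0-\nu_L|\leq3$. Pass to a subsequence along which $\nu_0-\nu_L\to\kappa$. For $s\in3\Z$, let $m_s$ be the mode of degree $\ell_0+s$ on the line.

Write $r=|x|$ and $\theta=\arg(x_1+ix_2)$. Let $e_\ell$ be the normalized positive multiple of $(\omega_1+i\omega_2)^\ell$. The density $|e_\ell|^2$ is independent of $\theta$ and concentrates on $\gamma$. Hence $e_{\ell+s}-e^{is\theta}e_\ell\to0$ in $L^2(S)$ for fixed $s$.

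Give $\mathbb T=\R/\frac{2\pi}3\Z$ its probability measure. For a smooth function $g=\sum_{s\in3\Z}g_se^{is\theta}$ on $\mathbb T$, define
$$U[g]=r^{-\frac{d-1}2}\sum_{|s|\leq K_N}g_sR_{m_s}e_{\ell_0+s}.$$
We let $K_N\to\infty$ so slowly that the above limits hold uniformly for $|s|\leq K_N$. With $\Psi=\lambda_L\psi+\kappa\vartheta$, Lemma~\ref{lem.lines} gives, in $L^2$,
\begin{gather}
r^{\frac{d-1}2}U[g]=-i\sqrt{\varrho/2}\;e_{\ell_0}\bigl(e^{i\Psi}g(\theta+\vartheta)-e^{-i\Psi}g(\theta-\vartheta)\bigr)+o(1),\label{shape}\\
(H-E_L)U[g]=-U[y]+o(1),\qquad y=\tfrac43(-i\partial_\theta+\kappa)^2g .\label{qm}
\end{gather}

Fix $g$ with $\|g\|=1$, supported within $\pi/12$ of $\pi/6$ in $\mathbb T$. As a function of $\theta$, it vanishes near $\pi\Z$. Let $u_N=2\Re U[g]$, so that $\|u_N\|^2\to2$. Since $\vartheta(1)=0$, \eqref{shape} shows that for some $\eps>0$
\begin{equation}\label{dark}
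u_N\to0\ \text{ in }L^2(\Omega),\qquad\Omega=B\cap\{|x_2|<2\eps,\ |x|>1-2\eps\}.
\end{equation}

\emph{The potential near one plane.} The symmetric kernel
$$\mathsf K(\phi,\phi')=y(\phi)g(\phi')+g(\phi)y(\phi')-\langle y,g\rangle\,g(\phi)g(\phi')$$
satisfies $\int_{\mathbb T}\mathsf K(\phi,\phi')\bar g(\phi')d\phi'=y(\phi)$. Set
$$w=1_{r>1/2}\,\frac{3\sqrt3}{4\pi r^2}\,\mathsf K(\theta+\vartheta,\theta-\vartheta),\qquad V_N=2\Re\bigl(we^{2i\ell_0\theta}\bigr).$$
The potentials $V_N$ are real and uniformly bounded. We claim that $\cR_N=(H+V_N-E_L)u_N$, which is bounded in $L^2$, satisfies
\begin{equation}\label{window}
1_{[E_L-R,E_L+R]}(H)\,\cR_N\to0\quad\text{for every }R .
\end{equation}
Write $\cR_N=2\Re(\cR'+\cR'')$, where
$$\cR'=(H-E_L)U[g]+we^{2i\ell_0\theta}\overline{U[g]},\qquad\cR''=we^{2i\ell_0\theta}U[g].$$
Up to an arbitrarily small error, $\cR''$ is a finite sum of eigenfunctions of $M$ with eigenvalues $3\ell_0+O(1)\sim\frac32\lambda_L$. Since $H\geq M^2$, it does not contribute to \eqref{window}.

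For $\cR'$, note that $e^{2i\ell_0\theta}\bar e_{\ell_0}=e_{\ell_0}$ and $w\varrho\,dr=\frac3\pi\mathsf K\,|d\vartheta|$. When $\theta$ is uniform on $\mathbb T$ and $\vartheta$ is uniform on $(0,\frac\pi3)$, the pair $(\theta+\vartheta,\theta-\vartheta)$ is uniform on $\mathbb T^2$. Thus \eqref{shape} and the Riemann--Lebesgue lemma give, for every smooth $h$,
\begin{align*}
\bigl\langle we^{2i\ell_0\theta}\overline{U[g]},U[h]\bigr\rangle&\to\frac12\int_0^1\!\!\int_{\mathbb T}w\varrho\,\bigl(\bar g(\theta-\vartheta)\bar h(\theta+\vartheta)+\bar g(\theta+\vartheta)\bar h(\theta-\vartheta)\bigr)d\theta dr\\
&=\iint_{\mathbb T^2}\mathsf K(\phi,\phi')\bar g(\phi')\bar h(\phi)\,d\phi d\phi'=\langle y,h\rangle .
\end{align*}
By \eqref{qm}, $\langle\cR',U[h]\rangle\to0$. Moreover, up to an arbitrarily small error, $\cR'$ is a finite sum of products of a radial function with some $e_{\ell_0+s}$, $s\in3\Z$. In degree $\ell_0+s$, the only eigenvalue that can lie in the window is $E_{m_s}$. Taking $h=e^{is\theta}$ proves \eqref{window}.

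\emph{Gluing.} Choose disjoint open arcs $I_j\subset\R/\pi\Z$, and let
$$Z_j=\{x\in B:\arg(x_1+ix_3)\in I_j\bmod\pi\}.$$
Let $O_j$ be a rotation of the $(x_1,x_3)$-plane by an angle in $I_j$. It preserves $\Omega$. By \eqref{shape}, $u_N$ concentrates on the $(x_1,x_2)$-plane and leaves no mass on the $x_2$-axis. So we can choose $N_j\to\infty$ such that $\phi_j=u_{N_j}\circ O_j^{-1}$ has mass at most $1/j$ outside $Z_j$. Define the bounded potential
$$V=\sum_j1_{Z_j}\,V_{N_j}\circ O_j^{-1},$$
and let $E_j$ be the value of $E_L$ for $N=N_j$. Since $(V-V_{N_j}\circ O_j^{-1})\phi_j\to0$, the sequence $\rho_j=(H+V-E_j)\phi_j$ is bounded and still satisfies \eqref{window}.

Let $v_j=e^{-it(H+V-E_j)}\phi_j$. Then $\|(H-E_j)v_j\|\leq\|\rho_j\|+\|V\|_\infty\|\phi_j\|\leq C$. Splitting the spectrum of $H$ at distance $R$ from $E_j$, we get
$$\Bigl|\frac d{dt}\langle v_j,\phi_j\rangle\Bigr|=|\langle v_j,\rho_j\rangle|\leq\frac CR+o(1)$$
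for every $R$, uniformly in $t$. Hence $v_j-\phi_j\to0$ uniformly on bounded time intervals. By \eqref{dark}, $v_j\to0$ in $L^2((0,T)\times\Omega)$, while $\|\phi_j\|^2\to2$. So \eqref{obs2} fails. Since $\phi_j\rightharpoonup0$, Lemma~\ref{lem.loc}(b), applied after adding a constant to $V$, shows that \eqref{obs1} fails as well. This proves Theorem~\ref{th.3}. \qed

\begin{thebibliography}{99}
\bibitem{AL} N. Anantharaman and M. L\'eautaud, Sharp polynomial decay rates for the damped wave equation on the torus, \emph{Anal. PDE} 7 (2014), 159--214.
\bibitem{ALM} N. Anantharaman, M. L\'eautaud and F. Maci\`a, Wigner measures and observability for the Schr\"odinger equation on the disk, \emph{Invent. Math.} 206 (2016), 485--599.
\bibitem{AM} N. Anantharaman and F. Maci\`a, Semiclassical measures for the Schr\"odinger equation on the torus, \emph{J. Eur. Math. Soc.} 16 (2014), 1253--1288.
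\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, \emph{SIAM J. Control Optim.} 30 (1992), 1024--1065.
\bibitem{BT} V. Bargmann and I. T. Todorov, Spaces of analytic functions on a complex cone as carriers for the symmetric tensor representations of $SO(n)$, \emph{J. Math. Phys.} 18 (1977), 1141--1148.
\bibitem{Bo} J. Bourgain, On the control problem for Schr\"odinger operators on tori, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2116, Springer, 2014.
\bibitem{BBZ} J. Bourgain, N. Burq and M. Zworski, Control for Schr\"odinger operators on 2-tori: rough potentials, \emph{J. Eur. Math. Soc.} 15 (2013), 1597--1628.
\bibitem{Bu} N. Burq, Semi-classical measures for inhomogeneous Schr\"odinger equations on tori, \emph{Anal. PDE} 6 (2013), 1421--1427; arXiv:1209.3739.
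\bibitem{BZ} N. Burq and H. Zhu, Observability of Schr\"odinger propagators on tori in rough settings, arXiv:2509.23965.
\bibitem{CFNS} G. Chen, S. A. Fulling, F. J. Narcowich and S. Sun, Exponential decay of energy of evolution equations with locally distributed damping, \emph{SIAM J. Appl. Math.} 51 (1991), 266--301.
\bibitem{CK} M. Christ and A. Kiselev, Maximal functions associated to filtrations, \emph{J. Funct. Anal.} 179 (2001), 409--425.
\bibitem{Ja} S. Jaffard, Contr\^ole interne exact des vibrations d'une plaque rectangulaire, \emph{Portugal. Math.} 47 (1990), 423--429.
\bibitem{Le} G. Lebeau, Contr\^ole de l'\'equation de Schr\"odinger, \emph{J. Math. Pures Appl.} 71 (1992), 267--291.
\bibitem{Ma} E. Machtyngier, Exact controllability for the Schr\"odinger equation, \emph{SIAM J. Control Optim.} 32 (1994), 24--34.
\bibitem{Sh} D. A. Sher, Joint asymptotic expansions for Bessel functions, \emph{Pure Appl. Anal.} 5 (2023).
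\bibitem{Wa} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.
\bibitem{We} A. Weinstein, Asymptotics of eigenvalue clusters for the Laplacian plus a potential, \emph{Duke Math. J.} 44 (1977), 883--892.
\bibitem{WZZ} J. Wu, T. Zhang and R. Zhou, Robust observability for Schr\"odinger equations with rough potentials on 2D compact hyperbolic surfaces, arXiv:2607.07017.
\end{thebibliography}

\end{document}
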